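# The Condensate Fraction of a Two-Dimensional Trapped Bose Gas

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine the condensate of a repulsive Bose gas in a two-dimensional (2D) harmonic trap in the thermodynamic limit. We work with the many-body Hamiltonian and make no mean-field approximation. The temperature is any fixed fraction $t<1$ of the ideal-gas transition temperature, and the coupling $g$ may lie anywhere between $N^{-1/10}$ and a constant. We prove that the condensate fraction is $2(1-t^2)E_3(\alpha)+o(1)$, where $E_3$ is an exponential integral and $\alpha$ is an explicit multiple of $\sqrt g\,\ln N$. Bose-Einstein condensation (BEC) therefore survives precisely when $g(\ln N)^2$ stays bounded. We also find the condensate wave function and show that there is no fragmentation.

PACS numbers: 03.75.Hh, 05.30.Jp, 05.70.Fh

## I. Introduction

Cold atoms can be confined so tightly along one axis that they move in a plane, and the coherence of such gases has been measured in detail [1]. In a harmonic trap the ideal 2D gas condenses below a temperature $T_c$, with condensate fraction $1-t^2$ at $t=T/T_c$ [2].

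Repulsion changes this. Mullin [3] deduced from Hohenberg's theorem [4] that there is no BEC in the thermodynamic limit, provided the density stays bounded. He then showed that the semiclassical Popov equations have no condensed solution in that limit, and he called for calculations at finite $N$ [5]. Later mean-field work found uncondensed solutions at every temperature [6], and condensed solutions at finite $N$ once the semiclassical approximation is dropped [7]. Fischer [8] gave a finite-size form of Hohenberg's inequality.

These results leave open how the ideal-gas condensate disappears as the interaction is turned on. Petrov, Holzmann and Shlyapnikov [9] estimated that the mean square phase difference across the cloud is of order $t\sqrt g\ln N$. Boettcher and Holzmann [10] computed the density matrix in the spin-wave approximation. Both calculations assume that only smooth phase fluctuations matter. Proofs of condensation are available for 2D ground states in the Gross-Pitaevskii limit [11]. At positive temperature they are available in three dimensions, in that limit [12] and, recently, for dilute hard spheres in the thermodynamic limit [13].

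Here we derive the whole 2D crossover from the Hamiltonian, by upper and lower bounds that agree. The answer confirms the spin-wave picture of Refs. 9 and 10, and it contains Mullin's conclusion without an assumption on the density. To our knowledge neither the threshold nor the crossover function has been proved before.

The upper bound adapts the method of McBryan and Spencer [14] and of Koma and Tasaki [15]. The main work is the lower bound. As in Ref. 13, we write the density matrix as an overlap of path measures and resample the midpoints of Brownian bridges. That paper then shifts particles along random routes, which gives a positive bound but not a sharp one. We instead turn the midpoints into independent integer currents and shift these by a real flow. The resulting vortex factor, familiar from Fröhlich and Spencer [16], is controlled with two inequalities of Regev and Stephens-Davidowitz [17].

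## II. THE THERMODYNAMIC LIMIT AND THE CONDENSATE

We use units $\hbar=2m=k_BT=1$, so the squared thermal wavelength is $\lambda^2=4\pi$. The trap is $V(x)=\omega^2|x|^2/4$. As in Ref. 5, we let $N\to\infty$ with $N\omega^2$ fixed. Thus $N\omega^2=\pi^2/6t^2$, with $0<t<1$ fixed. On bosonic Fock space let

$$H=\sum_i\big(-\Delta_i+V(x_i)-\mu\big)+g\sum_{i<j}v(x_i-x_j).\tag{1}$$

The fixed potential $v\ge0$ is even, continuous and compactly supported, with $\int v=1$ and Fourier transform $\hat v>0$. An example is a Gaussian times the self-convolution of a nonnegative even bump. The state is $e^{-H}/Z$, and $\mu$ is chosen so that the particle number $\mathcal N$ has mean $N$. Let $\gamma$ be the one-body density matrix and $N_0$ its largest eigenvalue.

The Thomas-Fermi density of $(1-t^2)N$ particles is

$$n(x)=\frac{(\mu_0-V(x))_+}{g},\qquad \mu_0=\omega\sqrt{\frac{g(1-t^2)N}{2\pi}}.\tag{2}$$

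It fills a disc of radius $R=2\sqrt{\mu_0}/\omega$.

**Theorem.** *Let $N\to\infty$ with $N^{-1/10}\le g\le\mathrm{const}$. Then, in operator norm,*

$$\big\|\gamma-|\Phi\rangle\langle\Phi|\big\|=o(N),\qquad \Phi(x)=\sqrt{n(x)}\;N^{-1/(4\lambda^2n(x))},\tag{3}$$

*where $\Phi=0$ outside the disc. In particular the second eigenvalue of $\gamma$ is $o(N)$, and*

$$\frac{N_0}{N}=2(1-t^2)E_3(\alpha)+o(1),\qquad \alpha=t\sqrt{\frac{3g}{16\pi^3(1-t^2)}}\;\ln N,\tag{4}$$

*with $E_3(\alpha)=\int_0^1u\,e^{-\alpha/u}du$.*

**Notation.** Put $\rho=g^{-1/2}$ and $L=\ln N$. Then $n(0)\asymp\rho$, $\mu_0\asymp1/\rho$ and $R^2\asymp N/\rho$. By passing to subsequences we may assume that either $L\le C\rho$ or $L/\rho\to\infty$, and that $g$ either tends to zero or is bounded below.

A *cell* is a square of small fixed side $\delta$, identified with its center $z\in\delta\mathbb Z^2$. It contains $N_z$ particles. We group the cells into square *blocks* of side $\asymp\sqrt\rho$. For a small fixed $\eta$, let $D_j$ be the union of the cells with $|z|\le(1-j\eta)R$. Constants $c,C$ may depend on the fixed parameters. "Almost all" cells, or pairs of cells, means all but a fraction $o(1)$. We write $d\Gamma$ for second quantization and $p(h)=-\mathrm{Tr}\ln(1-e^{-h})$.

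**Paths.** In the Feynman-Kac representation [18], a configuration $\mathcal X$ consists of Brownian paths $x_i:[0,1]\to\mathbb R^2$, called *links*, joined end to end into loops. Its weight is $e^{-\mathcal U}$, where

$$\mathcal U=\int_0^1\Big[\sum_i(V(x_i(\tau))-\mu)+g\sum_{i<j}v(x_i(\tau)-x_j(\tau))\Big]d\tau.\tag{5}$$

Let $\mathbb P$ and $\mathbb E$ refer to the normalized measure. Let $P^j_{xx'}$ be the bridge measure of duration $j$, with mass $p_j(x,x')=(4\pi j)^{-1}e^{-|x-x'|^2/4j}$. Regrouping the permutation sum gives two standard identities. Summing over links that lie on loops of length $j$,

$$\mathbb E\sum F=\mathbb E\int dx\int P^j_{xx}(dw)\,F\,e^{-\mathcal U(\mathcal X\cup w)+\mathcal U(\mathcal X)}.\tag{6}$$

Summing over strings of $j$ consecutive links in longer loops,

$$\mathbb E\sum F=Z^{-1}\int\mathfrak m(d\mathcal X)\int P^j_{xx'}(dw)\,F\,e^{-\mathcal U(\mathcal X\cup w)}.\tag{7}$$

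In Eq. (7), $\mathcal X$ consists of loops and one open string from $x'$ to $x$, and the free measure $\mathfrak m$ does not depend on $j$. The endpoint density of $Z^{-1}e^{-\mathcal U}\mathfrak m$ is $\gamma(x,x')$.

Take $j=1$, drop the interactions of $w$, and use $2\gamma(x,x')\le\gamma(x,x)+\gamma(x',x')$ and $\int e^{-V}\le CN$. For $\mu\le C$ this gives

$$\mathbb E\,\#\{\text{links of diameter}>r\}\le CNe^{-cr^2}.\tag{8}$$

## III. THE DENSITY PROFILE

Say that a random point measure $\hat m$ of mean mass at most $N$ *follows $n$* if

$$\sum_{|z|\le2R}\mathbb E\Big|\varphi*\hat m(z)-n(z)\int\varphi\Big|=o(N)\tag{9}$$

for every Schwartz function $\varphi$. By density it suffices to check this when $\hat\varphi\in C_c^\infty$. Approximation from above and below then extends it to the indicator of a cell.

**Lemma 1.** *If $g\to0$, then $\mu/\mu_0\to1$ and $\hat n=\sum_i\delta_{x_i}$ follows $n$. The restriction of $\gamma$ to $|x|>(1+\eta)R$ has norm $o(N)$. Also $\langle e^{\mu_0\mathcal N/2}\rangle\le e^{C\mu_0N}$.*

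*Proof.* For a trial chemical potential $\nu\in[\mu_0/2,2\mu_0]$ put $\nu'=\nu+2\rho^{-3/2}$ and

$$n_\nu=\frac{(\nu'-V)_+}g,\qquad W_\nu=\frac g2\int n_\nu^2,\qquad h_\nu=-\Delta+(V-\nu')_++\rho^{-3/2}.$$

Write $|m|_v^2=\iint v(x-y)\,dm\,dm$. We have $|n_\nu|_v^2\le\int n_\nu^2$, and Jensen's inequality gives $g\,v*n_\nu\ge(\nu'-V)_+-C\omega^2$. Completing the square therefore yields

$$H_\nu\ge d\Gamma(h_\nu)-W_\nu+\tfrac g2|\hat n-n_\nu|_v^2.\tag{10}$$

The ideal gas with Hamiltonian $h_\nu$ has density at most $\sum_ke^{-k\rho^{-3/2}}/4\pi k\le C\ln\rho$. For fixed $k$ we have $\omega^2\,\mathrm{Tr}\,e^{-kh_\nu}\to k^{-2}$, and the Golden-Thompson inequality gives

$$\omega^2\,\mathrm{Tr}\,e^{-kh_\nu}\le e^{-k\rho^{-3/2}}(k^{-2}+\nu'/k).$$

This gas thus has $t^2N+o(N)$ particles, of which $o(N)$ lie in $V\le\nu'$. Hence $\partial_\nu p(h_\nu)=t^2N+o(N)$.

As a trial state, displace this gas coherently by a smooth approximation to $\sqrt{n_\nu}$ that varies on the scale $R$. The added kinetic energy is $O(\rho)$. By Wick's rule the interaction terms involving the thermal gas are $O(gN\ln\rho)$. Together with Eq. (10) this gives, uniformly in $\nu$,

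$$\ln Z_\nu=p(h_\nu)+W_\nu+o(N/\rho).\tag{11}$$

By convexity we may differentiate, so $\langle\mathcal N\rangle_\nu=t^2N+\int n_\nu+o(N)$ inside the interval. Hence $\mu/\mu_0\to1$. The exponential moment also follows from Eq. (11).

For a one-body operator $B$, Eqs. (10), (11) and the variational principle give

$$\mathrm{Tr}\,B\gamma+\tfrac g2\langle|\hat n-n_\mu|_v^2\rangle\le p(h_\mu-B)-p(h_\mu)+o(N/\rho).$$

With $B=0$ we get $\langle|\hat n-n|_v^2\rangle=o(N\rho)$. If $\hat\varphi\in C_c^\infty$, then $\sum_z|\varphi*m(z)|^2\le C|m|_v^2$, by the sampling inequality for band-limited functions and $\hat v>0$. The Schwarz inequality now gives Eq. (9).

Finally take $B=\eta\mu_0|\varphi\rangle\langle\varphi|$, with $\varphi$ normalized and supported in $|x|>(1+\eta)R$. Then $h_\mu-B\ge\rho^{-3/2}$, and interlacing of eigenvalues bounds the difference of pressures by $C\ln\rho$. So $\langle\varphi,\gamma\varphi\rangle=o(N)$, uniformly in $\varphi$. ∎

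**Lemma 2.** *Suppose $\mu\le C/\rho$. For every block $B$,*

$$\mathbb E\,e^{cX_B}\le e^{C\rho},\qquad X_B=g\sum_{z\in B}\int_0^1N_z(\tau)^2d\tau.\tag{12}$$

*Proof.* We localize in Fock space, as in Refs. 12 and 19. Let $0\le\chi\le1$ equal one on $B$ and vanish outside the concentric square $B'$ three times as wide, with $|\nabla\chi|\le C/\sqrt\rho$. Put $\chi_2=\chi^2/\sqrt2$ and $\chi_1=(1-\chi_2^2)^{1/2}$. Then

$$|\nabla\chi_1|^2+|\nabla\chi_2|^2\le C\chi^2/\rho,\qquad 1-\chi_1^2(x)\chi_1^2(y)\ge\tfrac12\chi^2(x)\chi^2(y).$$

Let $J$ be the second quantization of the isometry $\varphi\mapsto\chi_1\varphi\oplus\chi_2\varphi$, and let $\tilde N_z=\sum_{x_i\in z}\chi^2(x_i)$. Two particles in one cell have $v\ge v(0)/2$. With Dirichlet conditions on $B'$, it follows that

$$J^*\big(H\otimes1+1\otimes d\Gamma(-\Delta_{B'})\big)J\le H+\sum_z\Big(\frac C\rho\tilde N_z-2cg\tilde N_z^2\Big)\le H-cg\sum_{z\in B}N_z^2+C\rho.$$

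Moreover $p(-\Delta_{B'})\le\sum_k|B'|/4\pi k^2\le C\rho$. The min-max principle and the Feynman-Kac formula give Eq. (12). ∎

By the Jensen and Schwarz inequalities, Lemma 2 implies, for each fixed $K$,

$$\sum_{z\in B}\langle N_z^2\rangle\le C\rho^3,\qquad \mathbb E\exp\Big(\frac K{\rho^2}\sum_{z\in B}\int_0^1N_z\,d\tau\Big)\le C_K.\tag{13}$$

## IV. AN UPPER BOUND ON COHERENCE

Let $a\ne b$ be cells, and let $\Pi$ project onto $N_a\le m_a$, $N_b\le m_b$. Let $\xi$ be bounded, Lipschitz and constant on each of the two cells. We claim that the trace norm obeys

$$\|1_a\gamma1_b\|_1\le\sqrt{m_a(m_b+1)}\;e^{\xi(b)-\xi(a)}\,\mathbb Ee^Y+\sqrt{\langle N_b\rangle\langle N_a(1-\Pi)\rangle},\tag{14}$$

where $Y=\sum_i\int_0^1|\nabla\xi(x_i(\tau))|^2d\tau$.

The left side is the supremum of $|\langle d\Gamma(A)\rangle|$ over contractions $A=1_bA1_a$. The part $d\Gamma(A)(1-\Pi)$ gives the last term, by the Schwarz inequality. The part $d\Gamma(A)\Pi$ has norm at most $\sqrt{m_a(m_b+1)}$, and conjugation by $e^{d\Gamma(\xi)}$ multiplies it by $e^{\xi(b)-\xi(a)}$. The conjugated Hamiltonian $H_\xi$ has real part $H-d\Gamma(|\nabla\xi|^2)$. Applying the numerical-range bound on each exterior power, and then Weyl's majorization, gives $\|e^{-H_\xi}\|_1\le\mathrm{Tr}\,e^{-\mathrm{Re}H_\xi}=Z\,\mathbb Ee^Y$. This proves Eq. (14).

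For $|a-b|\ge3R/L$ choose $\xi=\xi_a-\xi_b$, where

$$\xi_a(x)=k_a\ln_+\frac{R/L}{\max(|x-a|,\ \rho+L)}.$$

Then $\rho^2\sum_B\sup_B|\nabla\xi|^2\le C\rho L(k_a^2+k_b^2)$. If this is bounded, Eq. (13) and convexity give $\mathbb Ee^{2Y}\le C$. If it tends to zero, then $\mathbb Ee^Y\to1$. For other pairs we use $\|1_a\gamma1_b\|_1^2\le\langle N_a\rangle\langle N_b\rangle$.

**The case $L\le C\rho$.** For $a\in D_5$ take $k_a=1/4\pi n(a)$. Then

$$\xi_a(a)=\frac L{8\pi n(a)}+o(1),\qquad \int n|\nabla\xi_a|^2=\frac L{16\pi n(a)}+o(1).$$

By Lemma 1 we can take $m_a=\delta^2n(a)+o(\rho)$ so that the last term of Eq. (14) is $o(\rho)$ for almost all pairs. Bound $|\nabla\xi|^2$ by its supremum on each cell. Replacing $N_z(\tau)$ by $\delta^2n(z)$ in the resulting bound on $Y$ makes a mean error $CL\rho^{-2}o(\rho)=o(1)$, on average over $a,b$. Uniform integrability then gives $\mathbb Ee^Y\le\exp\int n|\nabla\xi|^2+o(1)$ for almost all pairs.

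For those pairs, $\|1_a\gamma1_b\|_1\le\delta^2\Phi(a)\Phi(b)+o(\rho)$. The remaining pairs contribute $o(N^2)$ to the sum of squares, by Lemma 1. With $\Phi_\eta=1_{D_5}\Phi$ we obtain the Hilbert-Schmidt bound

$$\|1_{D_5}\gamma1_{D_5}\|_{\rm HS}^2\le\|\Phi_\eta\|^4+o(N^2).\tag{15}$$

**The case $L/\rho\to\infty$.** Here $\|\Phi\|^2=o(N)$, so we must show $\|\gamma\|=o(N)$. We first check that $\mu\le C/\rho$, and that $\gamma$ has norm at most $\eta N$ outside a disc of area $CN/\rho$. If $g\to0$, this is Lemma 1.

If $g$ is bounded below, a coherent trial state gives $\ln Z\ge c\mu^3N$ for $\mu\ge1$, while convexity gives $\ln Z\le CN+\mu N$. So $\mu\le C$. Also

$$0\ge-\ln Z\ge\tfrac12\mathrm{Tr}\,V\gamma-\mu N-p(-\Delta+V/2).$$

Thus $\mathrm{Tr}\,V\gamma\le CN$, which provides the disc.

Inside the disc take $k_a=K/L$ and $m_a=K\rho$. Then $\xi_a(a)\ge K/3$ and $\mathbb Ee^Y\to1$. Use $1-\Pi\le(N_a+N_b)/K\rho$ and Eq. (13) to sum the squares of Eq. (14). The result is at most $C(K^2e^{-4K/3}+1/K)N^2$. Pairs closer than $3R/L$ add $O(N^2/L^2)$. Letting $K\to\infty$ and then $\eta\to0$ proves the theorem in this case.

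From now on $L\le C\rho$.

## V. DEPLETED CELLS ARE RARE

An average density bound does not exclude an empty wall across the cloud, so the lower bound needs a local estimate. Let $\mathcal G$ be the event that

- $\mathcal N\le N^2$;
- $X_B\le C_0\rho$ for every block meeting $|x|\le4R$;
- every link has diameter at most $C_0\sqrt\rho$.

For large $C_0$, Eq. (8) and Lemmas 1 and 2 give $\mathbb P(\mathcal G^c)\le N^{-20}$. On $\mathcal G$, the Schwarz inequality gives

$$g\int_0^1\#\{i:|x_i(\tau)-x|\le4\rho^{1/10}\}\,d\tau\le C\rho^{-2/5}\qquad(|x|\le3R).\tag{16}$$

The *center* of a link is $z_i=(x_i(0)+x_i(1))/2$. Call the link *tame* if $|x_i(1)-x_i(0)|\le\rho^{1/10}$ and it stays within $\rho^{1/10}$ of its center. Let $S_z$ count the tame links with center in the cell $z$.

**Lemma 3.** *There is $c_1>0$ such that, for any $k$ cells of $D_1$ at mutual distances at least $L$,*

$$\mathbb P(S_z<c_1\rho\text{ in all }k\text{ cells})\le N^{-5}+e^{-ckL^{9/10}}.\tag{17}$$

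*Proof.* If $\rho\ge L^2$, the argument below gives the bound $N^{-5}$ already for $k=1$. So we may assume that the cells are $\sqrt\rho$ apart. Let $S$ be the sum of their $S_z$. Let $\mathbb P_\theta$ be the measure with energy $\mathcal U_\theta=\mathcal U+\theta S$, where $0\le\theta\le\rho^{-1/10}$. Equations (6) and (7) hold for it too. We will show that

$$\mathbb Ee^{-\theta S}\ge N^{-10}\quad\Longrightarrow\quad\mathbb E_\theta S_z\ge2c_1\rho\ \text{ for each of the cells}.\tag{18}$$

Integration then gives $\mathbb Ee^{-\theta S}\le\max(N^{-10},e^{-2c_1\theta k\rho})$. Markov's inequality with $\theta=\min(\rho^{-1/10},5L/c_1k\rho)$ gives Eq. (17). Under the hypothesis of Eq. (18), $\mathbb P_\theta(\mathcal G^c)\le N^{-10}$.

*The cost of new paths.* Let $\mathcal X$ satisfy the first two conditions of $\mathcal G$. By a *segment* we mean a free bridge of $\asymp\rho$ links, with ends in $|x|\le2R$, whose mean moves at most $C\sqrt\rho$ per link. At time $d$ from the nearer end, its position is Gaussian with variance $\asymp d$.

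That Gaussian convolved with $v$ has $\ell^2$ norm at most $C(1+d)^{-1/2}$ over the cells, and decays rapidly from block to block. Applying the Schwarz inequality in each block bounds the mean interaction of the segment with $\mathcal X$ by

$$Cg\rho^{3/2}\sum_{d\le C\rho}(1+d)^{-1/2}\le C.$$

Blocks beyond $4R$ are negligible because $\mathcal N\le N^2$. The mean trap energy of a segment is also at most $C$. Its mean contribution to $\theta S$ is at most $C\theta\sum_d(1+d)^{-1}\le C\theta\ln\rho$.

In a string of $O(\ln\rho)$ segments, the mean of $v$ between times $\tau$ and $\tau'$ is at most $C/(1+\min(d(\tau),|\tau-\tau'|))$. The mean self-interaction is therefore $o(1)$. By Eq. (16), one additional tame link also costs $o(1)$.

*Low surrounding density.* Let $\mathcal A$ be the event that the time-averaged number of particles within $K\sqrt\rho$ of $z$ is at most $c_0\rho^2$. On $\mathcal G\cap\mathcal A$ we insert a new loop.

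Choose an integer $j\asymp\rho$ with $\eta\mu_0j\ge20$, and put $J=\lceil\ln\rho\rceil$. The loop consists of one tame link with both ends in the cell $z$, followed by $J$ segments of $j$ links. The $J-1$ junctions range over the square of side $\sqrt j$ centered at $z$. Between points of this square, $jp_j\ge e^{-4}$. So the free measure of these loops dominates $ce^{-4J}/\rho$ times a probability law with independent uniform junctions.

Under that law the position on any segment other than the first and last has density at most $(C/\rho)e^{-c|x-z|^2/\rho}$. The mean interaction of such a segment with $\mathcal X$ is at most $C(c_0+e^{-cK^2})$. We fix $K$ and $c_0$ to make this at most one. The term $V-\mu$ contributes at most $-10$ per segment, because $z\in D_1$. Equation (6) and Jensen's inequality give

$$\mathbb E_\theta S_z\ge c\rho^{-1}e^{5J}\,\mathbb P_\theta(\mathcal G\cap\mathcal A)\ge\rho\,\mathbb P_\theta(\mathcal G\cap\mathcal A).$$

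This proves Eq. (18) if $\mathbb P_\theta(\mathcal G\cap\mathcal A)\ge1/3$.

*High surrounding density.* Otherwise, with probability at least $1/2$, the event $\mathcal G$ holds and at least $c_0\rho^2$ links start within $(K+C_0)\sqrt\rho$ of $z$. By Eq. (6), the mean number of these on loops of length at most $j$ is $O(\rho\ln\rho)$. Each of the others begins a string of $j$ links, from $x$ to $x'$ say, in a longer loop.

We replace that string by a segment of $j$ links from $x$ to $y\in z$, a tame link from $y$ to $y'\in z$, and a segment of $2j$ links from $y'$ to $x'$. We have $p_j(x,y)\ge c/\rho$ and

$$p_{2j}(y',x')\ge\tfrac12e^{-|x-y'|^2/4j}\,p_j(x,x')\ge c\,p_j(x,x').$$

By Jensen's inequality the total weight of the replacements is at least

$$\frac c\rho\,p_j(x,x')\,e^{-\mathcal U_\theta(\mathcal X)}\ge\frac{c\,e^{-\mu j}}\rho\int P^j_{xx'}(dw)\,e^{-\mathcal U_\theta(\mathcal X\cup w)}.$$

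Now use Eq. (7) for the lengths $j$ and $3j+1$. A link is the $(j+1)$st member of at most one string of the latter length. Hence $\mathbb E_\theta S_z\ge(c/\rho)(c_0\rho^2/2-C\rho\ln\rho)$, which proves Eq. (18). ∎

## VI. REDUCTION TO INDEPENDENT CURRENTS

**Decoupling.** Call a tame link with $|z_i|\le3R$ a *candidate*. Condition on the endpoints of all links, on which links are candidates, and on the whole of every other link.

For a pair containing a candidate $i$, the interaction $U_{ij}$ has an upper bound $b_{ij}$ that depends only on these data. If $j$ is a candidate, take $b_{ij}=g\|v\|_\infty1(|z_i-z_j|\le3\rho^{1/10})$. Otherwise take $g\|v\|_\infty$ times the time that $j$ spends within $2\rho^{1/10}$ of $z_i$. On $\mathcal G$, Eq. (16) gives $\sum_jb_{ij}\le C\rho^{-2/5}$.

Following Edwards and Sokal [20], expand

$$e^{-U_{ij}}=e^{-b_{ij}}+(e^{-U_{ij}}-e^{-b_{ij}}),$$

and call the pair bonded if the second term is chosen. Given the paths, bonds are independent and have probabilities at most $b_{ij}$. Call a candidate *free* if it has no bond.

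Given the bonds, the free links are independent of each other and of the rest. Each is a bridge conditioned to be tame and weighted by $e^{-\int V}=1-o(1)$. The density of its midpoint displacement $x_i(\frac12)-z_i$ therefore converges to $G(x)=\pi^{-1}e^{-|x|^2}$, both in $L^1$ and locally uniformly.

The centers of the free links follow $n$. To see this, note that the mean number of links that are not tame, or are bonded candidates, is $o(N)$. So the midpoints of the free links follow $n$, by Lemma 1. If $\hat\varphi\in C_c^\infty$, write $\varphi=G*\psi$ with $\psi$ a Schwartz function. Conditional independence gives

$$\sum_{|z|\le2R}\mathbb E\Big|\sum_{i\ \rm free}\big[\psi(z-x_i(\tfrac12))-\varphi(z-z_i)\big]\Big|\le o(N)+C\sqrt{R^2N}=o(N),$$

which proves the assertion.

Lemma 3 also transfers to free links. On $\mathcal G$, bonding half of $\lceil c_1\rho\rceil$ given candidates requires $c_1\rho/4$ bonds from an independent family of total mean $C\rho^{3/5}$. This has probability at most $N^{-10}$. So, outside an event of probability $N^{-5}$, every cell of $D_1$ with $S_z\ge c_1\rho$ contains at least $c_1\rho/2$ free centers.

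**Edges.** Fix a small $\varepsilon>0$. The constants in $O(\varepsilon)$ and $O(\sqrt\varepsilon)$ below do not depend on $\varepsilon$ or $\delta$. For $\delta$ small enough, Riemann sums provide finitely many nonzero $r\in\delta\mathbb Z^2$, at most one from each pair $\pm r$, and weights $p_r,p_0>0$ such that

$$\sum_rp_r\ge1-\varepsilon,\qquad\sum_rp_r\,r\otimes r=\sigma^2I,\qquad\sigma^2\ge\tfrac12-\varepsilon.\tag{19}$$

They can be chosen so that, for all $x$ and all $x'$ in the cell $0$,

$$\sum_rp_r\frac{1_r(x)+1_{-r}(x)}{2\delta^2}+p_0\sum_{i=1,2}\frac{1_0(x)+1_{\delta e_i}(x)}{2\delta^2}\le\Big(1-\frac\varepsilon2\Big)G(x-x').$$

We may thus assign a free link centered in the cell $z$ to the *long edge* $(z-r,z+r)$ with probability $p_r$, to each *short edge* $(z,z+\delta e_i)$ with probability $p_0$, and otherwise to no edge. The midpoint of an assigned link is uniform on the two end cells of its edge.

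Condition also on the assignments and on all unassigned midpoints. Of the $m_e$ links assigned to an edge $e$, a number $k_e$ have their midpoint in the head cell. These *currents* $k_e$ are independent and binomial with parameters $(m_e,\frac12)$. The numbers $M_z$ of assigned midpoints in the cells satisfy $M=\mathrm{const}-\operatorname{div}k$. Let $\pi(M)$ be their conditional law.

**The overlap.** The affinity of two finite measures is $\int\sqrt{dP\,dP'}$. It is monotone and jointly concave, and it does not decrease when the same map is applied to both measures.

Let $X$ and $X'$ be the sets of positions at times $\frac12$ and $0$. Their joint density $P(X,X')$ is the square of the kernel of $e^{-H/2}/\sqrt Z$. Hence, as in Ref. 13,

$$\gamma(x,y)=\iint\sqrt{P(X\cup x,X')\,P(X\cup y,X')}\;dX\,dX',$$

where $dX$ is Lebesgue measure divided by $|X|!$ in each particle-number sector. So $\int_a\int_b\gamma$ is the affinity of two measures in the variables $(x,y,X,X')$.

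We lower this affinity by requiring the removed point to be an assigned midpoint, and again by retaining all the conditioned data. Given $M$, the assigned midpoints are independent and uniform in their cells. Integrating them out gives, for $a\ne b$,

$$\delta^{-2}\int_a\!\int_b\gamma\ \ge\ \mathbb E\sum_M\sqrt{M_a\,\pi(M)\,(M_b+1)\,\pi(M-1_a+1_b)}.\tag{20}$$

It remains to estimate $\mathcal A_{ab}=\sum_M\sqrt{\pi(M)\,\pi(M-1_a+1_b)}$.

## VII. SPIN WAVES AND VORTICES

### A. Gaussian smoothing of the currents

Let $B(k)=2^{-m}\binom mk$, and let $\phi_s$ be the centered Gaussian density of variance $s$ on the line.

**Lemma 4.** *Let $m\to\infty$ with $1\le s\le m/100$. There is an even, compactly supported $U\ge0$ with smooth square root such that $\tilde B(k)=(\phi_s*U)(k-m/2)$ satisfies*

$$\sum_k(\tilde B-B)_+\le Cme^{-cm^2/s},\qquad\sum_k\tilde B\ge1-e^{-cm},\qquad\int\frac{U'^2}U=\frac{1+o(1)}{m/4-s}.$$

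*Proof.* Define

$$u(y)=\frac1{2\pi}\int_{-\pi}^\pi\cos^m(\theta/2)\,e^{s\theta^2/2-iy\theta}\,d\theta.$$

This function is real and even, $|u|\le1$, and $(\phi_s*u)(k-m/2)=B(k)$ exactly. For $|y|\le m/10$, let $\kappa\in[-\frac12,\frac12]$ solve $\frac m2\tanh\frac\kappa2-s\kappa=y$. Move the contour to $\theta=\beta-i\kappa$. At the saddle point $\beta=0$ the integrand equals

$$A=\cosh^m(\kappa/2)\,e^{-s\kappa^2/2-y\kappa}\le e^{-cy^2/m}.$$

Since $|\cos(\theta/2)|^2=\cosh^2(\kappa/2)-\sin^2(\beta/2)$, its modulus on the new contour is at most $Ae^{-m\beta^2/30}$. The vertical sides contribute $O(2^{-m}A)$. Laplace's method gives, uniformly,

$$u=\frac{(1+o(1))A}{\sqrt{2\pi\big(\frac m4\operatorname{sech}^2\frac\kappa2-s\big)}}>0,\qquad\frac{u'}u=-\kappa+o(m^{-1/2}).$$

Take $U=u\chi^2(y/m)$, where $0\le\chi\le1$ is smooth and even, equals one on $[-\frac1{40},\frac1{40}]$, and vanishes outside $[-\frac1{20},\frac1{20}]$. Dominated convergence on the scale $y\asymp\sqrt m$ gives the last assertion.

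The function $u-U$ is nonnegative on $|y|\le m/10$. So $\tilde B-B\le Ce^{-cm^2/s}$ for $|k-m/2|\le3m/40$, and beyond this range $\tilde B$ is itself a Gaussian tail. This gives the first assertion. The second holds because $|\tilde B-B|\le Ce^{-cm^2/s}$ for $|k-m/2|\le m/80$. ∎

Fix a sufficiently small $c_2>0$ and consider the edges in $D_1$ with $m_e\ge c_2\rho$. Take $s=c_3L$, with $c_3$ so small that on these edges $s\le\varepsilon m_e/100$ and the first error in Lemma 4 is at most $N^{-10}$. Replace $B$ on these edges by the normalized $\max(B,\tilde B)$. This changes $\mathcal A_{ab}$ by $o(1)$.

The new law is a mixture. With probability at least $1-e^{-c\rho}$, independently on each such edge, $k_e$ is drawn jointly with a real variable $y_e$ from a density proportional to

$$U_e(y_e)\,\phi_s(k_e-m_e/2-y_e).\tag{21}$$

Call a short edge *open* if this happens. Give each long edge a route of short edges joining its ends, in a translation-invariant way. Call a long edge open if this happens for it and its route is open. Condition on the set of open edges and on the currents of all other edges. By concavity it suffices to bound the conditional affinity.

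### B. A flow from $a$ to $b$

Call a short edge in $D_1$ *bad* if it is not open. By Lemma 3 and the independence of the later choices, $k$ edges at mutual distances at least $2L$ are all bad with probability at most

$$2^k\big(2N^{-5}+e^{-ckL^{9/10}}\big).\tag{22}$$

Put $k_0=\lceil L^{1/5}\rceil$ and $\ell=\exp(L^{3/10})$. Call a set *sparse* if no disc of radius $\ell^2$ contains $k_0$ of its points at mutual distances at least $2L$. There are at most $CN(C\ell^4)^{k_0}=N^{1+o(1)}$ tuples to exclude. So the bad edges are sparse with probability $1-o(1)$.

Fix $a,b\in D_5$ with $|a-b|\ge R/L$, and let $d$ be one plus the distance to $\{a,b\}$. Equation (22) with $k=1$ shows that, with probability $1-o(1)$,

$$\sum_{e\ \rm bad}d_e^{-2}\le\ell^{-100}.\tag{23}$$

We assume both properties from now on.

Join plaquettes of the lattice across every short edge that is not open, and call the resulting components *faces*. By sparseness, each bounded face has diameter at most $L^2$, and the unbounded face stays within $L^2$ of the complement of $D_1$. By Eq. (23), no face separates $a$ from $b$. Planar duality then gives a path of open short edges from $a$ to $b$. Let $\Gamma$ be its unit flow.

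Consider the vector field

$$\frac1{2\pi}\Big(\frac{x-a}{|x-a|^2}-\frac{x-b}{|x-b|^2}\Big).$$

Off the segment $[a,b]$ it has a bounded stream function. Cut this function off smoothly, on the scale $R$, in $D_3\setminus D_4$. We obtain a field $\mathbf j$ supported in $D_3$, with $\operatorname{div}\mathbf j=\delta_a-\delta_b$. Away from the two end cells, $|\mathbf j|\le C/d$ and $|\nabla\mathbf j|\le C/d^2$.

For a short edge $e$, let $F_e$ be the flux of $\mathbf j$ through the dual edge. Then $\Gamma-F=\nabla^\perp h_0$ for a plaquette function $h_0$ that vanishes on the unbounded face. On each face replace $h_0$ by one of its values there, and call the result $h_*$.

The flow $\tilde F=\Gamma-\nabla^\perp h_*$ lives on open edges. On each face, $|h_*-h_0|$ is at most the sum of $|F_e|$ over its bad edges. Hence $|\tilde F_e|\le L^C/d_e$, and Eq. (23) gives $\sum(\tilde F_e-F_e)^2=o(1)$.

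We now move most of this flow onto the long edges. On each open long edge $(z-r,z+r)$ with $z\ne a,b$ put

$$f_e=\frac{\delta^2p_r}{2\sigma^2}\,r\cdot\mathbf j(z),$$

and put zero on the other long edges. On the short edges, let $f$ be $\tilde F$ minus these long-edge flows carried along their routes. Then $\operatorname{div}f=\operatorname{div}\Gamma$, $|f_e|\le C$ and $\sum f_e^2\le CL$.

If $\mathbf j$ were constant and all edges open, Eq. (19) would make the routed flow equal to $F$. So on short edges $f=\tilde F-F+O(d^{-2})$, with an additional $O(d^{-1})$ near a long edge that is not open.

Call a cell $z$ *typical* if all its long edges are open and have $m_e\ge(1-\varepsilon)\delta^2p_rn(z)$. The free centers follow $n$, so the mean fraction of atypical cells in $D_2$ is $o(1)$. Consequently $\sum_{\rm atypical}d_z^{-2}=o(L)$ with probability $1-o(1)$, for almost all $a,b$. Since $L\le C\rho$, we then have

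$$\sum_e\frac{f_e^2}{2m_e}\le\sum_{z\ne a,b}\frac{\delta^2|\mathbf j(z)|^2}{8(1-\varepsilon)\sigma^2n(z)}+o(1)\le(1+O(\varepsilon))\frac L{16\pi}\Big(\frac1{n(a)}+\frac1{n(b)}\Big)+o(1).\tag{24}$$

In the last step each pole contributes $\ln R/2\pi n$ to $\sum\delta^2|\mathbf j|^2/n$, the remainder is $O(\rho^{-1}\ln L)$, and $\ln R\le L/2+C$.

### C. The vortex factor

Let $\Lambda$ be the lattice of flows

$$\nabla^\perp h+\sum_{e\ \rm long,\ open}t_e\,(e-\text{route of }e).$$

Here the $t_e$ are integers, and $h$ is an integer function on the faces that vanishes on the unbounded one. These flows have no divergence. The flow $w=\Gamma-f$ lies in their real span, with coordinates $h=h_*$ and $t_e=-f_e$. Define

$$\Theta(x)=\sum_{l\in\Lambda}e^{-|x+l|^2/2s}.$$

We use two results of Ref. 17. The first holds for every lattice and all $x,w$:

$$\Theta(x+w)\,\Theta(x-w)\,\Theta(0)^2\ge\Theta(x)^2\,\Theta(w)^2.\tag{25}$$

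The second states that, for each $x\in\mathbb R^j$, the ratio $\sum_{k\in\mathbb Z^j}e^{-A(k+x)}/\sum_{k\in\mathbb Z^j}e^{-A(k)}$ does not increase when the positive definite quadratic form $A$ increases. By Poisson summation this ratio is the mean of $\cos(2\pi q\cdot x)$ over integer vectors $q$ with weights $e^{-\pi^2A^{-1}(q)}$.

**Lemma 5.** *$\Theta(w)/\Theta(0)\to1$, uniformly under the assumptions of part B.*

*Proof.* The ratio is at most one. Let $\mathcal D(h)=|\nabla^\perp h|^2$. The routes have bounded length, so the squared norm of the flow with coordinates $(h,t)$ is at most $C(\mathcal D(h)+|t|^2)$. By monotonicity we may use this larger form. The variables $t_e$ then factor out and contribute $\prod(1-O(e^{-cs})f_e^2)=1-o(1)$.

What remains is a gas of integer charges $q$ on the bounded faces, with Coulomb energy $\mathcal D^{-1}(q)=\sup_h[2q\cdot h-\mathcal D(h)]$. We replace this energy by one of finite range.

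For each square $B$ of side $3\ell$ centered on $\ell\mathbb Z^2$, let $Q_B(q)$ be the same supremum over $h$ supported on faces inside $B$. The squares fall into 16 families of mutually separated squares. Hence $Q=\frac1{16}\sum_BQ_B\le\mathcal D^{-1}$, and $Q$ is positive definite. By monotonicity again, it suffices to show that the mean of $\cos(2\pi q\cdot h_*)$ tends to one under the weights $e^{-csQ(q)}$.

Suppose that each component of the support of $h$ has diameter at most $\ell$. Placing each component in a square and using the Schwarz inequality gives $Q^{-1}(h)\le16\mathcal D(h)$. A shifted Gaussian lattice sum is at most the centered one, so Chernoff's bound gives

$$\mathrm{Prob}(|q\cdot h|\ge x)\le2e^{-csx^2/\mathcal D(h)}.\tag{26}$$

Take for $h$ signed sums of indicators of faces. This shows that $k$ separated single-plaquette faces are all charged with probability at most $2^{k+1}e^{-csk}$. So with probability $1-o(1)$ the charged plaquettes are sparse, and $|q|\le\ell$ on every face.

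Call the bad edges and charged plaquettes *defects*. Form *clusters* by joining defects at distance at most $10\ell$. By sparseness, each cluster has diameter at most $Ck_0\ell$ and is covered by $2k_0$ discs of radius $2L$.

We next show that the clusters meeting $D_2$ are neutral. Around the center of each covering disc take the function that equals one up to radius $L^3$ and falls logarithmically to zero at radius $\sqrt\ell$. Let $h$ be the maximum of these functions. It is constant on each face, and $q\cdot h$ is the total charge of the cluster. Also $\mathcal D(h)\le Ck_0/\ln\ell\le CL^{-1/10}$.

There are only $N^{1+o(1)}$ functions of this form. For each one that is constant on the faces and zero on the unbounded face, Eq. (26) bounds the probability of $|q\cdot h|\ge1$ by $2e^{-cL^{11/10}}$. Hence all these clusters are neutral with probability $1-o(1)$.

Let $q_S$ be the restriction of $q$ to the faces of a cluster $S$. Recall that $\nabla^\perp h_*\equiv-\tilde F$ modulo one. If $S$ misses $D_2$, then $q_S\cdot h_*$ is an integer. If $S$ is neutral, sum $\tilde F$ along dual paths from one of its faces to the others. There are at most $L^C$ faces, each of charge at most $\ell$, and the paths have length at most $Ck_0\ell$. So $q_S\cdot h_*$ lies within $\ell^5/d$ of an integer, where $d$ is evaluated at any defect of $S$. Therefore

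$$\sum_S\big(1-\cos2\pi q_S\cdot h_*\big)\le C\ell^{10}\sum_{\rm defects}d^{-2}.$$

By Eqs. (23) and (26), the right side has mean at most $C\ell^{10}(\ell^{-100}+Le^{-cs})=o(1)$.

Finally, different clusters do not interact through $Q$. Reversing the charges of one cluster thus preserves both the weight and the set of clusters. The mean of $\cos(2\pi q\cdot h_*)$ is therefore the mean of $\prod_S\cos(2\pi q_S\cdot h_*)$, and this product tends to one in probability. ∎

### D. The affinity

The numbers $M$ depend only on the class of $k$ modulo $\Lambda$, and adding $\Gamma$ to $k$ moves one particle from $a$ to $b$. So the conditional affinity is at least the affinity between the laws of $(y,k+\Lambda)$ and $(y+f,k+\Gamma+\Lambda)$.

Put $x=k-m/2-y$ and $\mathbf U=\prod U_e$. By Eq. (21) these two laws have densities

$$C_*\mathbf U(y)\,\Theta(x)\qquad\text{and}\qquad C_*\mathbf U(y-f)\,\Theta(x-w),$$

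with a common normalization $C_*$.

Let $\vartheta_e(y)=\sum_k\phi_s(k-m_e/2-y)$. This function is even, and $\vartheta_e-1$ and $\vartheta_e''$ are $O(e^{-cs})$. Since $U_e$ is even, shifting $\vartheta_e$ by $f_e$ changes $\int U_e\vartheta_e$ by a factor $1+O(e^{-cs}f_e^2)$. It follows that $C_*\mathbf U(y)\Theta(x\pm w)$ and $C_*\mathbf U(y-f)\Theta(x)$ have total mass $1+o(1)$.

Equation (25) and the arithmetic-geometric mean inequality give

$$\sum_\pm\Big(\sqrt{\Theta(x\pm w)}-\sqrt{\Theta(x)}\Big)^2\le\Theta(x+w)+\Theta(x-w)+\Big(2-4\sqrt{\tfrac{\Theta(w)}{\Theta(0)}}\Big)\Theta(x).$$

By Lemma 5, the right side integrates to $o(1)$ against $C_*\mathbf U(y)$. By the Schwarz inequality we may thus replace $\Theta(x-w)$ by $\Theta(x)$ in the affinity, with error $o(1)$. The affinity then factorizes:

$$\prod_e\frac{\int\sqrt{U_e(y)U_e(y-f_e)}\;\vartheta_e(y)\,dy}{\int U_e\vartheta_e}\ge\prod_e\Big(1-Ce^{-cs}f_e^2-(1+O(\varepsilon))\frac{f_e^2}{2m_e}\Big).$$

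Here we used $\int\big(\sqrt{U(y)}-\sqrt{U(y-f)}\big)^2dy\le\frac14f^2\int U'^2/U$ and Lemma 4. With Eq. (24) we conclude that, for almost all $a,b\in D_5$,

$$\mathbb E\,\mathcal A_{ab}\ge\frac{\Phi(a)\Phi(b)}{\sqrt{n(a)n(b)}}-O(\varepsilon)-o(1).\tag{27}$$

## VIII. A CONDENSATE, BUT HOW LARGE?

On average at most $\varepsilon N$ free links are unassigned, so Lemma 1 gives

$$\sum_{a\in D_5}\mathbb E\Big(\sqrt{M_a}-\delta\sqrt{n(a)}\Big)^2\le\sum_{a\in D_5}\mathbb E\,|M_a-\delta^2n(a)|\le\varepsilon N+o(N).$$

Multiply Eq. (20) by $\delta^2\Phi(a)\Phi(b)$ and sum over the pairs that satisfy Eq. (27). The other pairs may be dropped, because $\gamma(x,y)\ge0$. By the Schwarz inequality, replacing $M_a$ and $M_b+1$ by $\delta^2n(a)$ and $\delta^2n(b)$ costs $O(\sqrt\varepsilon)N^2$. Since $\varepsilon$ is arbitrary,

$$\langle\Phi_\eta,\gamma\,\Phi_\eta\rangle\ge\|\Phi_\eta\|^4-o(N^2).\tag{28}$$

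This matches the upper bound. Expanding the square and using Eqs. (15) and (28), we find

$$\big\|1_{D_5}\gamma1_{D_5}-|\Phi_\eta\rangle\langle\Phi_\eta|\big\|_{\rm HS}^2=o(N^2).$$

By Lemma 1, the annulus between $D_5$ and radius $(1+\eta)R$ contains $O(\eta)N+o(N)$ particles, and $\gamma$ has norm $o(N)$ beyond it. Since $\gamma$ is a positive operator of trace $N$, it differs from $1_{D_5}\gamma1_{D_5}$ by $O(\sqrt\eta)N+o(N)$ in norm. Letting $\eta\to0$ proves Eq. (3).

The variable $u=n(x)/n(0)$ is uniformly distributed with respect to area on the disc. Hence

$$\|\Phi\|^2=2(1-t^2)N\int_0^1u\,e^{-\alpha/u}du,\qquad\alpha=\frac{\ln N}{2\lambda^2n(0)}.$$

Inserting Eq. (2) gives Eq. (4) and completes the proof of the theorem. ∎

There are thus three regimes within the range of couplings covered.

- If $g(\ln N)^2\to0$, the condensate fraction has its ideal value $1-t^2$.
- If $g(\ln N)^2$ has a positive finite limit, part of the Thomas-Fermi cloud is condensed. The condensate is narrower than the cloud, since the factor $N^{-1/(2\lambda^2n(x))}$ is smallest at the edge.
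- If $g(\ln N)^2\to\infty$, no orbital is macroscopically occupied. This includes the fixed coupling of Ref. 5.

Experiments have finite $N$, and $N$ enters Eq. (4) only through $\sqrt g\ln N$. This is consistent with finding condensates in finite samples although there is none in the limit at fixed $g$. We have not estimated the rate of convergence. The proof is for the grand-canonical state and for soft potentials of positive type, and it does not locate the Kosterlitz-Thouless transition.
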